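\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The Rankin--Selberg problem in arbitrary weight]
{On the Rankin--Selberg problem for cusp forms of arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b(\nu)$ be the normalized Fourier coefficients of a vector-valued
holomorphic cusp form for the modular group, of any positive real weight and
with any unitary multiplier system. We show that
\[
\sum_{\nu\le x}\|b(\nu)\|^2=Ax+O\bigl(x^{3/5-1/885+\e}\bigr).
\]
This breaks the exponent $3/5$ of Rankin and Selberg for forms of half-integral
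weight, where the sum is a first moment of central values of quadratic twists.
It also gives a power saving over Selberg's bound $n^{k/2-1/5}$ for the
coefficients of cusp forms on noncongruence subgroups.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In this paper we lower the exponent $3/5$ in the Rankin--Selberg problem for
cusp forms which have no Euler product. The main examples are forms of
half-integral or general real weight, and forms on noncongruence subgroups.
They can be treated together as vector-valued forms, which we now define.

Write $\Gamma=\mathrm{SL}(2,\ZZ)$, $e(t)=e^{2\pi it}$ and $\tau=u+iy$. Let $\cF$
be the standard fundamental domain and $d\mu=y^{-2}du\,dy$. By a \emph{cusp form
of weight} $k>0$ we mean a holomorphic function $f$ on the upper half-plane,
with values in a finite-dimensional Hilbert space, which tends to zero uniformly
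as $y\to\infty$ and satisfies
\begin{equation}\label{aut}
f(\gamma\tau)=(c\tau+d)^k\,v(\gamma)f(\tau)
\qquad\Bigl(\gamma=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in\Gamma\Bigr)
\end{equation}
with unitary operators $v(\gamma)$. Inner products are linear in the first
variable. On diagonalizing the operator attached to $\tau\mapsto\tau+1$ one gets
\[
f(\tau)=\sum_{\nu>0}b(\nu)\,\nu^{(k-1)/2}e(\nu\tau).
\]
Here $\nu$ runs over finitely many classes modulo $1$, and vectors $b(\nu)$
belonging to different classes are orthogonal. Define $\Delta_f(x)$ by
\[
\sum_{\nu\le x}\|b(\nu)\|^2=A_fx+\Delta_f(x),\qquad
A_f=\frac{3(4\pi)^k}{\pi\Gamma(k)}\int_{\cF}y^k\|f(\tau)\|^2d\mu .
\]
The letter $\e$ stands for a small positive number which may change from line
to line. Implied constants may depend on $\e$, on $f$, and on fixed weight
functions.

The classical bound of Rankin \cite{Ra} and Selberg \cite{Se1} is
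\begin{equation}\label{RS}
\Delta_f(x)\ll x^{3/5}.
\end{equation}
Selberg \cite{Se2} pointed out that the method applies to vector-valued forms.
He deduced that the coefficients of a cusp form of weight $k$ on any subgroup of
finite index in $\Gamma$ satisfy
\begin{equation}\label{Sel}
a(n)\ll n^{k/2-1/5}.
\end{equation}
For general cofinite groups one has the weaker exponents $2/3$ and $k/2-1/6$ of
Good \cite{Go}; see Bernstein--Reznikov \cite{BR} for Maass forms.

The first improvement of \eqref{RS} is due to Huang \cite{Hu}. For Hecke
eigenforms of level one and integral weight he obtained
\[
\Delta_f(x)\ll x^{3/5-1/560+\e},
\]
and Dasgupta, Leung and Young \cite{DLY} have since reached the exponent $4/7$.
These proofs start from the factorization of the Rankin--Selberg series as
$\zeta(s)L(s,\mathrm{sym}^2f)$, which has no counterpart for the forms mentioned
above. As far as we know, \eqref{RS} has not been improved for half-integral
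weight, nor has \eqref{Sel} for general subgroups or general real weights.
Our main result is

\begin{theorem}\label{T1}
For every cusp form $f$ of weight $k>0$ we have
\begin{equation}\label{main}
\Delta_f(x)\ll x^{106/177+\e},\qquad \frac{106}{177}=\frac35-\frac1{885}.
\end{equation}
\end{theorem}

\begin{corollary}\label{C1}
Let $F$ be a holomorphic cusp form of real weight $k>0$, with a unitary
multiplier system, on a subgroup of finite index in $\Gamma$. Then its Fourier
coefficients at any cusp satisfy
\[
a(n)\ll n^{k/2-1/5-1/1770+\e}.
\]
\end{corollary}

This applies, with $k=\alpha/2$, to the coefficients of
$\prod_{n\ge1}(1-q^n)^\alpha$ for every real $\alpha>0$.

\begin{corollary}\label{C2}
Let $g=\sum a_g(n)e(n\tau)$ be a cusp form in Kohnen's plus space of weight
$l+\frac12$ and level $4$. Then, with a constant $B_g$,
\begin{equation}\label{half}
\sum_{n\le x}|a_g(n)|^2n^{1/2-l}=B_gx+O(x^{106/177+\e}).
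\end{equation}
Consequently, let $F$ be a cuspidal Hecke eigenform of level one and weight
$2l$, with normalized eigenvalues $\lambda_F(n)$, and let $D$ run over the
fundamental discriminants with $(-1)^lD>0$. Then, with a constant $B_F>0$,
\begin{equation}\label{twists}
\sum_{|D|m^2\le x}L(\tfrac12,F\otimes\chi_D)
\biggl(\sum_{d\mid m}\frac{\mu(d)\chi_D(d)}{\sqrt d}
\lambda_F\Bigl(\frac md\Bigr)\biggr)^2=B_Fx+O(x^{106/177+\e}).
\end{equation}
\end{corollary}

Theorem~\ref{T1} rests on an estimate for an oscillatory sum. For $\lambda>0$
put $c(\lambda)=\sum_{m^2\nu=\lambda}\|b(\nu)\|^2$, where $m$ runs over positive
integers. For a fixed smooth real function $W$ supported in $[\frac12,2]$ let
\[
S(N,T)=\sum_\lambda c(\lambda)\,W(\lambda/N)\,e\bigl(T(\lambda/N)^{1/4}\bigr).
\]

\begin{theorem}\label{T2}
For $T\ge1$ and $0<N\le T^{50/33}$ we have
\[
S(N,T)\ll N\,(T^4/N^3)^{1/74}.
\]
\end{theorem}

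The range which matters is $N\approx T^{3/2}$. For comparison, the bound
$T^{2/5}N^{3/4+\e}$ of Huang, Sun and Zhang \cite{HSZ} for such sums in integral
weight is nontrivial when $N>T^{8/5}$.

The proof of Theorem~\ref{T2} has two ingredients. The first is the generating
series of Cohen \cite{Co} and Kuznetsov \cite{Ku}, which we use as a Bargmann
transform \cite{Ba} of the sequence $b(\nu)$. Vectors localized in phase space
play a similar part in the work of Blomer, Jana and Nelson \cite{BJN}. By
unfolding, $S(N,T)$ becomes an average of correlations between one function on
$\CC$ and its images under many area-preserving shears. The second ingredient is
that these shears nearly commute, while the phases which accompany them do not.
After the Cauchy--Schwarz inequality and a change of variable we are left with
the norm of an explicit matrix of phases, free of any automorphic quantity, and
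van der Corput's method applies. The underlying principle is that non-commuting
unitary operators cannot all have large expectation in one state. For
anticommuting operators it is familiar in quantum information theory (see
\cite{HO}).

The exponent in \eqref{main} is surely not the true one. It cannot go below
$1/2$ in this generality, since for Dedekind's eta-function one has
$|b(\nu)|^2=\nu^{1/2}$ whenever $b(\nu)\ne0$.

\section{The work of Rankin and Selberg}

We recall what is needed from the classical argument. The function
$y^k\|f(\tau)\|^2$ is $\Gamma$-invariant and decays exponentially at the cusp,
so it is bounded. Parseval's identity gives, for all $x>0$,
\begin{equation}\label{Hecke}
\sum_{\nu\le x}\|b(\nu)\|^2\ll x,\qquad C(x):=\sum_{\lambda\le x}c(\lambda)\ll x .
\end{equation}
Integration of $y^k\|f\|^2$ against the Eisenstein series of $\Gamma$
(see \cite{Ra,Se2}) shows that
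\[
Z(s)=\sum_\lambda c(\lambda)\lambda^{-s}=\zeta(2s)\sum_\nu\|b(\nu)\|^2\nu^{-s}
\]
is regular in $\CC$ apart from a simple pole at $s=1$ with residue
$\zeta(2)A_f$. It has polynomial growth in vertical strips and satisfies
\[
Z(s)=X(s)Z(1-s),\qquad
X(s)=(2\pi)^{4s-2}\frac{\Gamma(1-s)\Gamma(k-s)}{\Gamma(s)\Gamma(s+k-1)} .
\]

Fix a smooth function $\rho\ge0$ of integral $1$ supported in $[-1,1]$, and put
\[
C_U(x)=\int C(xe^{t/U})\rho(t)\,dt .
\]
Fix also a smooth real $V$ supported in $[\frac12,2]$ with
$\sum_{j\in\ZZ}V(2^{-j}t)=1$ for $t>0$. The next lemma is a smoothed form of the
Voronoi formula for the Rankin--Selberg problem (compare \cite{IMT}).

\begin{lemma}\label{L1}
Let $W(t)=t^{-5/8}V(t)$. For large $x$ and $1\le U\le x$,
\[
C_U(x)-\zeta(2)A_fx\ll U^{4/3}x^\e+\sum_N\frac{(Nx)^{3/8}}{N}\max_T|S(N,T)|.
\]
Here $N=2^j$ runs over $1\ll N\le U^4x^{\e-1}$, and
$3(Nx)^{1/4}\le T\le6(Nx)^{1/4}$.
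\end{lemma}

\begin{proof}
Let $\tilde\rho(s)=\int e^{st}\rho(t)\,dt$, which decays rapidly in vertical
strips. Mellin inversion and the functional equation give
\begin{gather*}
C_U(x)=\zeta(2)A_fx+Z(0)+\sum_\lambda\frac{c(\lambda)}{\lambda}J(\lambda x),\\
J(Y)=\frac1{2\pi i}\int_{(-1)}\frac{X(s)}{s}\,\tilde\rho(s/U)\,Y^s\,ds .
\end{gather*}
Moving the line to the left we find $J(Y)\ll_B U^2(U^4/Y)^B$ for every $B\ge1$.
We insert the factors $V(\lambda/N)$; the terms with $N>U^4x^{\e-1}$ are then
negligible.

Choose $\sigma_0\in(\frac14,\frac13]$ with $\sigma_0\ne k$. On the line
$\Re s=\sigma_0$ we have
\begin{align*}
X_\pm(s)&:=\int_0^\infty Y^{3/8}e(\pm4Y^{1/4})\,Y^{-s-1}dY\\
&\phantom{:}=4(8\pi)^{4s-3/2}\,\Gamma(\tfrac32-4s)\,e^{\pm\frac{\pi i}2(3/2-4s)} .
\end{align*}
By Stirling's formula there are constants $c_\pm$ such that on this line
\[
X(s)/s=c_+X_+(s)+c_-X_-(s)+O\bigl((1+|s|)^{-4\sigma_0}\bigr).
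\]
We move the integral for $J$ to $\Re s=\sigma_0$, passing at most the pole
$s=k$. As $4\sigma_0>1$, it follows that for $Y\ge1$
\[
J(Y)=\sum_\pm c_\pm\int(Ye^{t/U})^{3/8}e\bigl(\pm4(Ye^{t/U})^{1/4}\bigr)\rho(t)\,dt
+O(Y^{1/3}).
\]
By \eqref{Hecke} the error term contributes $O(U^{4/3}x^\e)$. The main terms give
$S(N,T)$ and its conjugate, with $T=4(Nxe^{t/U})^{1/4}$.
\end{proof}

Since $c(\lambda)\ge0$, we have
\begin{equation}\label{mono}
C_U(xe^{-1/U})\le C(x)\le C_U(xe^{1/U}),
\end{equation}
so the smoothing can be removed at the cost $O(x/U)$. The trivial bound
$S(N,T)\ll N$ leads to the error $x/U+U^{3/2}x^\e$, and the choice $U=x^{2/5}$
recovers \eqref{RS} up to $x^\e$. The largest terms then have
$N\approx x^{3/5}$ and $T\approx x^{2/5}$.

\section{The asymptotic formula for the mean square}

We deduce Theorem~\ref{T1} from Theorem~\ref{T2}. Take $U\asymp x^{71/177}$ in
Lemma~\ref{L1}. Then $N\ll x^{107/177+\e}$. For small $\e$ and large $x$ this
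gives $N\le x^{25/41}$, which implies $N\le T^{50/33}$. By Theorem~\ref{T2} the
sum over $N$ is
\[
\ll\sum_N(Nx)^{3/8}(x/N^2)^{1/74}
\ll x^{\frac38\cdot\frac{284}{177}-\frac1{74}\cdot\frac{37}{177}+\e}
=x^{106/177+\e}.
\]
The term $U^{4/3}x^\e$ is smaller, and $x/U\ll x^{106/177}$. Hence \eqref{mono}
yields
\[
C(x)=\zeta(2)A_fx+O(x^{106/177+\e}).
\]
By \eqref{Hecke} this holds for all $x>0$. Finally
\[
\sum_{\nu\le x}\|b(\nu)\|^2=\sum_{m\ge1}\mu(m)C(x/m^2),
\]
and the error terms are summable because $106/177>1/2$. This gives
\eqref{main}.

The proof of Theorem~\ref{T2} occupies Sections 4--7.

\section{Formulas for the Cohen--Kuznetsov series}

With $I_{k-1}$ the modified Bessel function, put
\begin{align*}
\tilde f(\tau,\zeta)
&=(2\pi)^{k-1}\sum_{m\ge0}\frac{(-2\pi i\zeta^2)^mf^{(m)}(\tau)}{m!\,\Gamma(m+k)}\\
&=\sum_\nu b(\nu)\,\zeta^{1-k}I_{k-1}(4\pi\sqrt\nu\,\zeta)\,e(\nu\tau).
\end{align*}
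This is an even entire function of $\zeta$. Differentiating \eqref{aut}, we get
by induction
\[
\frac{f^{(m)}(\gamma\tau)}{m!\,\Gamma(m+k)}
=v(\gamma)\sum_{n=0}^m\frac{c^{m-n}(c\tau+d)^{k+m+n}}{(m-n)!}\,
\frac{f^{(n)}(\tau)}{n!\,\Gamma(n+k)} .
\]
Summation over $m$ gives the transformation law of Cohen and Kuznetsov,
\begin{equation}\label{CK}
\tilde f\Bigl(\gamma\tau,\frac{\zeta}{c\tau+d}\Bigr)
=(c\tau+d)^k\,e\Bigl(\frac{-c\zeta^2}{c\tau+d}\Bigr)v(\gamma)\tilde f(\tau,\zeta).
\end{equation}

For $w,z\in\CC$ write $w\cdot z=\Re(\bar wz)$ and $w\wedge z=\Im(\bar wz)$. We
always put $z=\xi+i\sigma$, and $dz$ denotes area measure. For $z\ne0$ define
\[
G_\tau(z)=y^{k/2}|z|^{k-1/2}e^{-\pi|z|^2-\pi z^2}\tilde f(\tau,z\sqrt y).
\]
This is even in $z$, and for $\xi\ge0$ it has the expansion
\begin{gather}
G_\tau(z)=y^{1/2}\sum_\nu b(\nu)e(\nu u)\,\phi(\sqrt{\nu y},z),\label{Gexp}\\
\phi(r,z)=|z|^{k-1/2}z^{1-k}I_{k-1}(4\pi rz)\,e^{-2\pi r^2-2\pi\xi z}.\notag
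\end{gather}
The standard asymptotics of $I_{k-1}$ show that, when $r|z|\gg1$,
\begin{equation}\label{gbound}
\phi(r,z)\ll r^{-1/2}e^{-2\pi(r-\xi)^2}.
\end{equation}
If moreover $\xi\gg|z|$, then
\begin{equation}\label{gasym}
\phi(r,z)=\frac{(|z|/z)^{k-1/2}}{\sqrt{8\pi^2r}}\,
e^{-2\pi(r-\xi)^2}e\bigl((2r-\xi)\sigma\bigr)
\Bigl(1+O\Bigl(\frac1{r|z|}\Bigr)\Bigr).
\end{equation}
For a large parameter $R$ and $X\ge1$ we set
\[
M_\tau(X)=\int_{R/4\le|z|\le4R,\ |\xi|\le X}\|G_\tau(z)\|^2dz,\qquad
M_\tau=M_\tau(4R).
\]

\begin{lemma}\label{L2}
\textup{(a)} Let $\gamma\in\Gamma$ and $\omega=(c\tau+d)/|c\tau+d|$. Then
\[
G_{\gamma\tau}(z)=\omega^kv(\gamma)\,G_\tau(\omega z).
\]

\textup{(b)} We have
\[
\int_{\cF}y^{1/2}M_\tau(X)\,d\mu\ll RX .
\]

\textup{(c)} If $|z|\ge4$ and $|z'-z|\le1$, then
\[
G_\tau(z')=e(z\wedge z')\,G_\tau(z)
+O\biggl(|z'-z|\Bigl(\int_{|p|\le2}\|G_\tau(z+p)\|^2dp\Bigr)^{1/2}\biggr).
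\]
\end{lemma}

\begin{proof}
(a) Apply \eqref{CK} with $\zeta=\omega z\sqrt y$, and use
$2icy/(c\tau+d)=1-\bar\omega^2$.

(b) For $y\ge\frac12$ we have $r=\sqrt{\nu y}\gg1$. Parseval's identity and
\eqref{gbound} give
\[
\int_{-1/2}^{1/2}M_{u+iy}(X)\,du
\ll Ry\sum_\nu\frac{\|b(\nu)\|^2}{r}\min\Bigl(1,\frac{X^2}{r^2}\Bigr)\ll RX,
\]
since $\sum_{r\le t}\|b(\nu)\|^2\ll t^2/y$ by \eqref{Hecke}. It remains to
integrate against $y^{-3/2}dy$.

(c) Write $G_\tau(z)=|z|^{k-1/2}e^{-\pi|z|^2}H(z)$ with $H$ entire. Then
\[
G_\tau(z+p)=|1+p/z|^{k-1/2}e^{-\pi|p|^2}e(z\wedge p)\,H_1(p),
\]
where $H_1(p)=|z|^{k-1/2}e^{-\pi|z|^2-2\pi\bar zp}H(z+p)$ is holomorphic in $p$.
By Cauchy's estimates, $H_1$ and $H_1'$ are bounded on $|p|\le1$ by a constant
times the $L^2$-norm of $H_1$ on $|p|\le2$. The assertion follows.
\end{proof}

\section{Unfolding of the basic integral}

Let $N$ and $T$ be as in Theorem~\ref{T2}, and put
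\begin{equation}\label{par}
\eta=\Bigl(\frac{T^4}{N^3}\Bigr)^{1/74},\qquad
R=\Bigl(\frac{T}{4\eta}\Bigr)^{1/2},\qquad
Q=\frac{\sqrt N}{R},\qquad L=\lceil\eta^{-8}\rceil .
\end{equation}
We have to show that $S(N,T)\ll\eta N$. By \eqref{Hecke} we may suppose that
$\eta$ is smaller than any given constant, and then $T$ is large. The hypothesis
gives $N^{133}\le T^{202}$, which is the same as $\eta^{69}N\ge T$. Since
$Q^2=4\eta N/T$, we obtain
\begin{equation}\label{sizes}
Q\ge\eta^{-34},\qquad Q/R\le4\eta,\qquad \eta R\ge1 .
\end{equation}

On the half-plane $w\cdot z>0$ define
\[
\varphi_w(z)=T\Bigl(\frac{w\cdot z}{\sqrt N}\Bigr)^{1/2},\qquad
\kappa_wz=z+\frac{iw\,\varphi_w(z)}{4\,w\cdot z}.
\]
The map $\kappa_w$ translates each line $w\cdot z=\text{const}$ along itself.
Thus it preserves area, and its inverse is obtained by changing the sign of the
second term. If $|w|\le4Q$, $|z|\le4R$ and $w\cdot z\ge\frac14\sqrt N$, then
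\begin{equation}\label{move}
|\kappa_w^{\pm1}z-z|\le8\eta R,\qquad \nabla_w\,\kappa_w^{\pm1}z\ll\eta R/Q .
\end{equation}

Fix a nonzero smooth $\psi\ge0$ supported in $[1,2]$. Let $W_1(t)=tW(t^2)$ for
$t>0$ and $W_1(t)=0$ otherwise, and put
\[
\Psi(w,z)=\psi\Bigl(\frac{|w|}Q\Bigr)\,\psi\Bigl(\frac{w\wedge z}{\sqrt N}\Bigr)\,
W_1\Bigl(\frac{w\cdot z}{\sqrt N}\Bigr).
\]
On the support of $\Psi$ we have
\begin{equation}\label{supp}
Q\le|w|\le2Q,\qquad\tfrac35R\le|z|\le\tfrac52R,\qquad
\sqrt{N/2}\le w\cdot z\le\sqrt{2N}.
\end{equation}
With $\Lambda_\tau=y^{-1/2}(\ZZ\tau+\ZZ)$, the basic integral is
\begin{gather*}
I=\int_{\cF}\sum_{w\in\Lambda_\tau}I(\tau,w)\,d\mu,\\
I(\tau,w)=\int_\CC\Psi(w,z)\,e\bigl(\tfrac34\varphi_w(z)\bigr)
\bigl\langle G_\tau(\kappa_wz),G_\tau(z)\bigr\rangle\,dz .
\end{gather*}
We have $I(\tau,w)\ll M_\tau$. For $\tau\in\cF$ and $0<\theta\le3$,
\begin{equation}\label{count}
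\#\{w\in\Lambda_\tau:\ |w|\le3Q,\ |\Im w|\le\theta Q\}\ll Q\sqrt y+\theta Q^2,
\end{equation}
where the first term is needed only for real $w$. So $I$ converges absolutely,
by Lemma~\ref{L2}(b).

\begin{lemma}\label{L3}
We have $I=c_\psi S(N,T)+O(\eta N)$, where $c_\psi>0$ depends only on $\psi$.
\end{lemma}

\begin{proof}
Every nonzero $w\in\Lambda_\tau$ is uniquely of the form $m(c\tau+d)/\sqrt y$
with $m\ge1$ and $(c,d)=1$. The definitions of $\Psi$, $\varphi_w$ and
$\kappa_w$ are compatible with a simultaneous rotation of $w$ and $z$. Hence
Lemma~\ref{L2}(a) gives $I(\tau,w)=I(\gamma\tau,m/\sqrt{\Im\gamma\tau})$, and
therefore
\begin{equation}\label{unf}
I=2\sum_{m\ge1}\int_0^\infty\!\!\int_0^1I(u+iy,m/\sqrt y)\,du\,\frac{dy}{y^2}.
\end{equation}

Let $w=m/\sqrt y\in[Q,2Q]$. Then $\varphi_w(z)=\varphi(\xi)$ depends on $\xi$
alone, and $\kappa_wz=z+i\varphi(\xi)/(4\xi)$. We insert \eqref{Gexp} and
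integrate over $u$, after which only the diagonal terms remain. Put
$r=\sqrt{\nu y}$ and $\lambda=m^2\nu$, so that
\[
wr=\sqrt\lambda,\qquad\varphi(r)=T(\lambda/N)^{1/4}.
\]
By \eqref{sizes} we have $r|z|\gg R/Q\gg1/\eta$, so \eqref{gasym} holds with
relative error $O(\eta)$. The arguments of $z$ and $\kappa_wz$ differ by
$O(\eta)$. The total phase is
\[
\tfrac34\varphi(\xi)+(2r-\xi)\frac{\varphi(\xi)}{4\xi}
=\varphi(\xi)+\varphi'(\xi)(r-\xi).
\]
Thus the term belonging to $\nu$ in $\int_0^1I(u+iy,w)\,du$ is
\[
\frac{y\|b(\nu)\|^2}{8\pi^2r}\int_\CC\Psi(w,z)\,e^{-4\pi(r-\xi)^2}
e\bigl(\varphi(\xi)+\varphi'(\xi)(r-\xi)\bigr)\bigl(1+O(\eta)\bigr)\,dz .
\]

Suppose that $N/4\le\lambda\le4N$. Then $r\asymp\xi\asymp R$, and
$\varphi''\ll T/R^2\ll\eta$ between $r$ and $\xi$. So the phase equals
$\varphi(r)+O(\eta(r-\xi)^2)$, while
$W_1(w\xi/\sqrt N)=W_1(wr/\sqrt N)+O(|r-\xi|/R)$. Integrating over $\sigma$ and
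$\xi$, we get
\[
\frac{y\,\psi(w/Q)\|b(\nu)\|^2}{16\pi^2}\int\psi(t)\,dt\;
\Bigl(W(\lambda/N)\,e\bigl(T(\lambda/N)^{1/4}\bigr)+O(\eta)\Bigr).
\]
For all other $\lambda$ we have $|r-\xi|\gg R+r$ on the support of $\Psi$. The
last bracket is then replaced by
$O\bigl((N/\lambda)^{1/2}e^{-c_0R^2(1+\lambda/N)}\bigr)$ with some $c_0>0$.
Finally,
\[
\int_0^\infty\psi\Bigl(\frac m{Q\sqrt y}\Bigr)\frac{dy}y=2\int\psi(t)\frac{dt}t
\]
does not depend on $m$. The lemma now follows from \eqref{unf} and
\eqref{Hecke}.
\end{proof}

\section{The estimates for the commutator phases}

No automorphic forms occur in this section. Let $\ell\in[1,3]$ be real and let
$C_0$ be a sufficiently large absolute constant. We call a pair $(w,z)$
\emph{admissible} if
\[
|w|\le3Q,\quad|\Im w|\ge\eta Q,\quad|z|\le3R,\quad|\xi|\ge C_0\eta R,\quad
\tfrac12\sqrt N\le w\cdot z\le2\sqrt N .
\]
Given $w$, we abbreviate $\kappa_h=\kappa_{w+h\ell}$ and
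$\varphi_h=\varphi_{w+h\ell}$ for integers $0\le h\le L$. For a point $p\in\CC$
we define
\begin{gather}
p_h=\kappa_0\kappa_h^{-1}p,\qquad z_{hj}=\kappa_h^{-1}p_j,\label{pts}\\
\Theta_{hj}=\tfrac34\bigl(\varphi_h(z_{hj})-\varphi_j(z_{hj})\bigr)
-p_h\wedge\kappa_jz_{hj}.\label{Theta}
\end{gather}
Let $\cM(w,p)$ be the matrix $(e(\Theta_{hj}))_{1\le h,j\le L}$, and let
$\|\cM\|$ denote its operator norm. By construction $\kappa_hz_{hj}=p_j$. If the
shears commuted, we would also have $\kappa_jz_{hj}=p_h$.

\begin{lemma}\label{L4}
\textup{(a)} If $(w,p)$ is admissible, then
\[
\kappa_jz_{hj}-p_h\ll\eta^{13}\qquad(1\le h,j\le L).
\]

\textup{(b)} Fix $z,w_0\in\CC$ and an integer $0\le g\le L$. Then
\[
\sum_{\substack{w\in w_0+\ell\ZZ\\ (w,z)\ \mathrm{admissible}}}
\|\cM(w,\kappa_g\kappa_0^{-1}z)\|\ll QL^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $(w,z)$ be admissible and $p=\kappa_g\kappa_0^{-1}z$. Part (a) concerns the
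case $g=0$.

\smallskip
\emph{Normalized coordinates.} Put
\[
a=w\cdot z,\qquad\varphi=T\Bigl(\frac a{\sqrt N}\Bigr)^{1/2},\qquad
\beta=\frac{\varphi\,\Im w}{4a\xi},\qquad\delta=\frac{\ell\xi}a,
\]
and $(r,s,t)=(g\delta,h\delta,j\delta)$. Admissibility and \eqref{par} give
\begin{equation}\label{small}
\beta\ll\frac{\eta R}{|\xi|}\le\frac1{C_0},\qquad \delta\ll\frac1Q,\qquad
r,s,t\ll\frac LQ .
\end{equation}
To a point $z'\in\CC$ we assign the coordinates
\[
P=(P^1,P^2)=(w\cdot z'/a,\ \Re z'/\xi),
\]
so that $z$ becomes $(1,1)$. Set
\[
H_s(P)=(P^1+sP^2)^{1/2},\qquad Y_s=H_s^{-1}\,(s,-1),\qquad
[P,P']=P^2P'^1-P^1P'^2 .
\]
Direct substitution shows that $\varphi_h$ becomes $\varphi H_s$, that the
product $\wedge$ becomes $\frac{\varphi}{4\beta}[\,\cdot\,,\cdot\,]$, and that
$\kappa_h^{\pm1}$ becomes
\[
K_s^{\pm1}P=P\pm\beta\,Y_s(P).
\]
From now on let
\[
P=K_rK_0^{-1}(1,1),\quad P_s=K_0K_s^{-1}P,\quad
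P_{st}=K_s^{-1}P_t,\quad E=K_tP_{st}-P_s .
\]
These are the coordinates of $p$, $p_h$, $z_{hj}$ and $\kappa_jz_{hj}-p_h$. They
are fixed holomorphic functions of $(r,s,t,\beta)$ near the origin of $\CC^4$.
Moreover
\[
\Theta_{hj}=\varphi\,\Phi(s,t),\qquad
\Phi(s,t)=\tfrac34\bigl(H_s(P_{st})-H_t(P_{st})\bigr)-\frac{[P_s,E]}{4\beta},
\]
where the dependence of $\Phi$ on $r$ and $\beta$ is not displayed.

\smallskip
\emph{The displacement.} For a vector field $Y$ write $YF=(Y\cdot\nabla)F$. Then
\[
B_{st}:=Y_sH_t=\frac{s-t}{2H_sH_t},\qquad Y_sY_t=-\frac{B_{st}}{H_t^2}\,(t,-1).
\]
In particular $Y_sY_s=0$. Since $[P,(t,-1)]=H_t(P)^2$, we also have
$[P,Y_sY_t]=-B_{st}$. Expand $E=K_tK_s^{-1}K_0K_t^{-1}P-K_0K_s^{-1}P$ about the
point $P$. The terms linear in $\beta$ cancel, and
\[
E=-\beta^2\bigl(Y_sY_t-Y_tY_s+Y_tY_0-Y_0Y_t+Y_0Y_s-Y_sY_0\bigr)+O(\beta^3).
\]
Hence $\Phi$ is holomorphic too, and
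\begin{equation}\label{wE}
[P_s,E]=2\beta^2\mathcal B+O(\beta^3),\qquad
\mathcal B:=B_{st}+B_{t0}+B_{0s}.
\end{equation}
The definition of $E$ shows that it vanishes identically when $s=0$, when $t=0$
and when $s=t$. So $E$ is $\beta^2st(s-t)$ times a holomorphic function. A
vector with coordinates $E$ has length $\ll|E|\sqrt N/|\Im w|$. Therefore
\[
\kappa_jz_{hj}-p_h\ll\frac{\sqrt N}{|\Im w|}\,\beta^2L^3|\delta|^3
\ll\frac{|\xi\Im w|\,T^2L^3}{N^2}\ll\frac{T^2L^3}{N^{3/2}}=\eta^{37}L^3 .
\]
This proves (a).

\smallskip
\emph{The phase.} From $P_{st}=P+\beta(Y_0-Y_s-Y_t)+O(\beta^2)$ we obtain
\[
H_s(P_{st})-H_t(P_{st})=H_s-H_t+\beta\,(2B_{st}+B_{0s}-B_{0t})+O(\beta^2),
\]
the right side being evaluated at $P$. Together with \eqref{wE} this gives
\[
\Phi(s,t)=\tfrac34(H_s-H_t)+\beta\bigl(B_{st}+\tfrac14B_{0s}-\tfrac14B_{0t}\bigr)
+O(\beta^2).
\]
It follows that
\[
\Phi^\circ(s,t):=\Phi(s,t)-\Phi(s,0)+\Phi(t,0)=\beta\mathcal B+O(\beta^2).
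\]
We have $\Phi(s,s)=0$. Also $\Phi(0,t)=-\Phi(t,0)$, because
$P_{0t}=P_{t0}=K_t^{-1}P$ and $E=0$ in both cases. So $\Phi^\circ$ vanishes
identically when $s=0$, $t=0$ or $s=t$.

At $\beta=0$ we have $P=(1,1)$ and
$B_{st}=\sinh\bigl(\frac12\log\frac{1+s}{1+t}\bigr)$. The Taylor series of
$\mathcal B$ then begins with $-\frac1{16}st(s-t)$. We conclude that
\begin{equation}\label{fact}
\Phi^\circ=\beta\,st(s-t)\,\Phi_1(r,s,t,\beta),\qquad
\Phi_1(0,0,0,0)=-\tfrac1{16},
\end{equation}
with $\Phi_1$ holomorphic near the origin.

\smallskip
\emph{The fourth moment of the norm.} We have
\begin{gather*}
\|\cM\|^4\le\operatorname{tr}\bigl((\cM\cM^*)^2\bigr)
=\sum_{h_1,h_2,j_1,j_2}e(\Xi),\\
\Xi=\Theta_{h_1j_1}-\Theta_{h_2j_1}+\Theta_{h_2j_2}-\Theta_{h_1j_2}.
\end{gather*}
In $\Xi$ we may replace $\Phi$ by $\Phi^\circ$. So $\Xi$ is the integral of
$\varphi\,\partial_s\partial_t\Phi^\circ$ over a rectangle. By \eqref{fact},
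\[
\partial_s\partial_t\Phi^\circ
=\beta\bigl(2(s-t)\Phi_1(0,0,0,\beta)+O(L^2|\delta|^2)\bigr).
\]
Put
\[
D=(h_1-h_2)(j_1-j_2)(h_1+h_2-j_1-j_2).
\]
If $D\ne0$, then its last factor is at least $1$ in absolute value, and by
\eqref{small}
\begin{equation}\label{Xi}
\Xi=-\frac{\varphi\beta\,D\,(\ell\xi)^3}{16\,a^3}
\Bigl(1+O\Bigl(\frac1{C_0}+\frac{L^2}Q\Bigr)\Bigr).
\end{equation}

Now let $w=w_0+n\ell$. The admissible $n$ are the integers in an interval of
length $O(Q)$. The number $\Im w$ is fixed, and so is
\[
\varphi\beta=\frac{T^2\Im w}{4\xi\sqrt N}.
\]
Thus $\Xi$ depends on $n$ only through $a=w_0\cdot z+n\ell\xi$. The formulas for
$\varphi$, $\beta$ and $\delta$ make $\Xi$ a holomorphic function of $a$ within
distance $\frac14\sqrt N$ of $[\frac12\sqrt N,2\sqrt N]$, and \eqref{small} and
\eqref{Xi} remain valid there. By \eqref{sizes} the relative error in \eqref{Xi}
is as small as we please. Cauchy's formula therefore gives
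\[
\Bigl|\frac{d^3\Xi}{dn^3}\Bigr|\asymp\lambda_3
:=\frac{|\Im w|\,|\xi|^5T^2|D|}{N^{7/2}}
=\frac{\eta^{72}}{16}\,\frac{|\Im w|}Q\Bigl(\frac{|\xi|}R\Bigr)^5|D| .
\]
By admissibility,
\[
\eta^{78}|D|\ll\lambda_3\ll\eta^{72}L^3\ll\eta^{48}.
\]

Van der Corput's third derivative test \cite[Theorem 5.11]{Ti} states that, if
$|\Xi'''|\asymp\lambda_3\le1$ on an interval of length $O(Q)$, then
\[
\sum_ne(\Xi)\ll Q\lambda_3^{1/6}+Q^{1/2}\lambda_3^{-1/6}.
\]
In our case this is $\ll Q\eta^8+Q^{1/2}\eta^{-13}|D|^{-1/6}$. The three factors
of $D$ are independent linear forms in four variables. Hence $O(L^3)$ quadruples
have $D=0$, and the sum of $|D|^{-1/6}$ over the others is $O(L^{7/2})$. So
\[
\sum_w\|\cM\|^4\ll QL^3+QL^4\eta^8+Q^{1/2}\eta^{-13}L^{7/2}\ll QL^3,
\]
since $Q\ge\eta^{-34}$. H\"older's inequality now gives (b).
\end{proof}

\section{The estimate for the oscillatory sum}

By Lemma~\ref{L3}, Theorem~\ref{T2} will follow from
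\begin{equation}\label{goal}
I\ll\eta Q^2R^2=\eta N .
\end{equation}
For $\tau\in\cF$ we have $y^{-1/2}<2$, so $\Lambda_\tau$ contains a real number
$\ell\in[1,3]$. We take the least one and use the notation of Section~6.

\smallskip
\emph{Removal of degenerate directions.} By \eqref{count} and
Lemma~\ref{L2}(b), the vectors with $|\Im w|<\eta Q$ contribute
$\ll(Q+\eta Q^2)R^2\ll\eta N$ to $I$. Let $\sum'$ denote summation over the
remaining $w\in\Lambda_\tau$ with $|w|\le3Q$. These lie in $O(Q/\sqrt y)$
horizontal rows, and each row consists of $\ell\sqrt y$ classes modulo
$\ell\ZZ$. So $\sum'$ involves $O(Q)$ classes and $O(Q^2)$ vectors, uniformly in
$\tau\in\cF$.

Let $\chi_0$ be a Lipschitz function with values in $[0,1]$, equal to $0$ on
$[-2,2]$ and to $1$ outside $[-3,3]$. Put
\[
\chi_w(z)=\Psi(w,z)\,\chi_0\Bigl(\frac{\xi}{C_0\eta R}\Bigr).
\]
By \eqref{move}, replacing $\Psi(w,z)$ by $\chi_w(z)$ changes $I(\tau,w)$ by
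$O(M_\tau(X))$ with $X=(3C_0+8)\eta R$. In view of Lemma~\ref{L2}(b), this
changes $I$ by $O(\eta N)$.

\smallskip
\emph{Shifting along the lattice.} We replace $w$ by $w+h\ell$ and average over
$1\le h\le L$. Since $\chi_{w+h\ell}-\chi_w\ll L/Q\ll\eta$, we arrive at
\begin{equation}\label{shift}
I=\int_{\cF}\sideset{}{'}\sum_w\int_\CC\chi_w(z)
\Bigl\langle\frac1L\sum_{h=1}^LF_h(z),G_\tau(z)\Bigr\rangle dz\,d\mu+O(\eta N),
\end{equation}
where $F_h(z)=e(\frac34\varphi_h(z))G_\tau(\kappa_hz)$. Fix $\tau$. By the
Cauchy--Schwarz inequality, the sum over $w$ in \eqref{shift} is
\begin{equation}\label{CS}
\ll(Q^2M_\tau)^{1/2}\Bigl(\sideset{}{'}\sum_wJ_w\Bigr)^{1/2},\qquad
J_w=\frac1{L^2}\sum_{h,j}\int_\CC|\chi_w(z)|\langle F_h(z),F_j(z)\rangle\,dz .
\end{equation}

\smallskip
\emph{The change of variable.} In the term $(h,j)$ of $J_w$ we substitute
\[
z=z_{hj}=\kappa_h^{-1}\kappa_0\kappa_j^{-1}p,
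\]
as in \eqref{pts}. This substitution preserves area, and
\[
\langle F_h(z),F_j(z)\rangle
=e\bigl(\tfrac34\varphi_h(z_{hj})-\tfrac34\varphi_j(z_{hj})\bigr)
\bigl\langle G_\tau(p_j),G_\tau(\kappa_jz_{hj})\bigr\rangle .
\]
The second bound in \eqref{move} gives $z_{hj}-\kappa_0^{-1}p\ll\eta RL/Q$. As
$\chi_w$ has Lipschitz constant $O(1/(\eta R))$, we may replace
$|\chi_w(z_{hj})|$ by $|\chi_w(\kappa_0^{-1}p)|$ at the cost $O(M_\tau L/Q)$.

Suppose that $\chi_w(\kappa_0^{-1}p)\ne0$. By \eqref{move}, the point $p$ and
all the points $p_g$ lie within $24\eta R$ of the support of $\chi_w$. Since
$C_0$ is large and $\eta$ is small, \eqref{supp} shows that $(w,p)$ and
$(w,p_g)$ are admissible. We may therefore combine Lemma~\ref{L4}(a) with
Lemma~\ref{L2}(c), and replace
\[
G_\tau(\kappa_jz_{hj})\quad\text{by}\quad
e(p_h\wedge\kappa_jz_{hj})\,G_\tau(p_h).
\]
The maps $p\mapsto p_h$ and $p\mapsto p_j$ preserve area, so by the
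Cauchy--Schwarz inequality this costs $O(\eta^{13}M_\tau)$. Recalling
\eqref{Theta}, we obtain
\[
J_w=\frac1{L^2}\int_\CC|\chi_w(\kappa_0^{-1}p)|\sum_{h,j}e(\Theta_{hj})
\langle G_\tau(p_j),G_\tau(p_h)\rangle\,dp+O(\eta^{13}M_\tau).
\]

The double sum is at most $\|\cM(w,p)\|\sum_{g=1}^L\|G_\tau(p_g)\|^2$ in
absolute value. In the term with index $g$ we take $z=p_g$ as the variable of
integration, so that $p=\kappa_g\kappa_0^{-1}z$. The factor $\|G_\tau(z)\|^2$ is
then independent of $w$, and
\begin{multline*}
\sideset{}{'}\sum_wJ_w\ll\eta^{13}Q^2M_\tau\\
+\frac1{L^2}\sum_{g=1}^L\int_{R/4\le|z|\le4R}\|G_\tau(z)\|^2
\sideset{}{'}\sum_{\substack{w\\(w,z)\ \mathrm{admissible}}}
\|\cM(w,\kappa_g\kappa_0^{-1}z)\|\,dz .
\end{multline*}
We apply Lemma~\ref{L4}(b) to each of the $O(Q)$ classes modulo $\ell\ZZ$. This
gives
\[
\sideset{}{'}\sum_wJ_w\ll(\eta^{13}+L^{-1/4})Q^2M_\tau\ll\eta^2Q^2M_\tau .
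\]
Hence \eqref{CS} is $\ll\eta Q^2M_\tau$. Integrating over $\cF$ by means of
Lemma~\ref{L2}(b), we obtain \eqref{goal}. This proves Theorem~\ref{T2}, and with
it Theorem~\ref{T1}.

\section{Subgroups of finite index and half-integral weight}

It remains to derive the corollaries. Let $F$ be as in Corollary~\ref{C1}, on a
subgroup $\Gamma'$, and let $\gamma_1,\dots,\gamma_J$ represent the cosets
$\Gamma'\backslash\Gamma$. The vector
\[
f=(F|_k\gamma_1,\dots,F|_k\gamma_J)
\]
satisfies \eqref{aut}, where each $v(\gamma)$ permutes the coordinates and
multiplies them by numbers of modulus one. It tends to zero as $y\to\infty$
because $F$ is cuspidal. The jump of $\Delta_f$ at $\nu$ is $\|b(\nu)\|^2$, so
Theorem~\ref{T1} gives $\|b(\nu)\|\ll\nu^{53/177+\e}$. The coordinates of
$b(\nu)\nu^{(k-1)/2}$ are the Fourier coefficients of $F$ at the various cusps,
and
\[
\frac{k-1}2+\frac{53}{177}=\frac k2-\frac15-\frac1{1770}.
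\]
This proves Corollary~\ref{C1}.

Next let $g$ be as in Corollary~\ref{C2}, let $k=l+\frac12$, and put
\[
g_j(\tau)=\sum_{n\equiv j\ (\mathrm{mod}\ 2)}a_g(n)e(n\tau/4)\qquad(j=0,1).
\]
By the plus condition, $\tau\mapsto\tau+1$ multiplies each $g_j$ by a root of
unity. Kohnen's description of the plus space \cite[Proposition 2]{Ko} (see also
\cite[\S5]{EZ}) gives
\[
\begin{pmatrix}g_0\\g_1\end{pmatrix}(-1/\tau)
=\pm\frac{(\tau/i)^k}{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}
\begin{pmatrix}g_0\\g_1\end{pmatrix}(\tau).
\]
So $(g_0,g_1)$ is a cusp form in our sense, and Theorem~\ref{T1} yields
\eqref{half}.

Finally let $g$ be an eigenform corresponding to $F$. By the formula of Kohnen
and Zagier \cite{KZ}, $|a_g(|D|)|^2|D|^{1/2-l}$ is a fixed positive multiple of
$L(\frac12,F\otimes\chi_D)$. The Shimura correspondence gives
\[
a_g(|D|m^2)=a_g(|D|)\,m^{l-1/2}\sum_{d\mid m}\mu(d)\chi_D(d)d^{-1/2}\lambda_F(m/d).
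\]
Substituting both into \eqref{half}, we obtain \eqref{twists}.

Two limitations should be noted. For a noncongruence subgroup,
Theorem~\ref{T1} concerns the mean square summed over all cusps, and we do not
obtain the same error term at a single cusp. Also, \eqref{twists} includes the
non-fundamental discriminants $Dm^2$; to sieve them out one would need estimates
uniform in the level, which we have not proved.

\begin{thebibliography}{99}

\bibitem{Ba} V. Bargmann, On a Hilbert space of analytic functions and an
associated integral transform I, Comm. Pure Appl. Math. \textbf{14} (1961),
187--214.

\bibitem{BR} J. Bernstein and A. Reznikov, Analytic continuation of
representations and estimates of automorphic forms, Ann. of Math. \textbf{150}
(1999), 329--352.

\bibitem{BJN} V. Blomer, S. Jana and P. D. Nelson, The Weyl bound for triple
product $L$-functions, Duke Math. J. \textbf{172} (2023), 1173--1234.

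\bibitem{Co} H. Cohen, Sums involving the values at negative integers of
$L$-functions of quadratic characters, Math. Ann. \textbf{217} (1975), 271--285.

\bibitem{DLY} A. Dasgupta, W. H. Leung and M. P. Young, The second moment of the
$\mathrm{GL}_3$ standard $L$-function on the critical line, preprint, 2024.

\bibitem{EZ} M. Eichler and D. Zagier, The theory of Jacobi forms, Birkh\"auser,
Boston, 1985.

\bibitem{Go} A. Good, Cusp forms and eigenfunctions of the Laplacian, Math. Ann.
\textbf{255} (1981), 523--548.

\bibitem{HO} M. B. Hastings and R. O'Donnell, Optimizing strongly interacting
fermionic Hamiltonians, Proc. 54th ACM Symposium on Theory of Computing, 2022,
776--789.

\bibitem{Hu} B. Huang, On the Rankin--Selberg problem, Math. Ann. \textbf{381}
(2021), 1217--1251.

\bibitem{HSZ} B. Huang, Q. Sun and H. Zhang, Analytic twists of
$\mathrm{GL}_2\times\mathrm{GL}_2$ automorphic forms, Math. Nachr. \textbf{296}
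(2023), 2366--2394.

\bibitem{IMT} A. Ivi\'c, K. Matsumoto and Y. Tanigawa, On Riesz means of the
coefficients of the Rankin--Selberg series, Math. Proc. Cambridge Philos. Soc.
\textbf{127} (1999), 117--131.

\bibitem{Ko} W. Kohnen, Modular forms of half-integral weight on $\Gamma_0(4)$,
Math. Ann. \textbf{248} (1980), 249--266.

\bibitem{KZ} W. Kohnen and D. Zagier, Values of $L$-series of modular forms at
the center of the critical strip, Invent. Math. \textbf{64} (1981), 175--198.

\bibitem{Ku} N. V. Kuznetsov, A new class of identities for the Fourier
coefficients of modular forms (in Russian), Acta Arith. \textbf{27} (1975),
505--519.

\bibitem{Ra} R. A. Rankin, Contributions to the theory of Ramanujan's function
$\tau(n)$ and similar arithmetical functions II, Proc. Cambridge Philos. Soc.
\textbf{35} (1939), 357--372.

\bibitem{Se1} A. Selberg, Bemerkungen \"uber eine Dirichletsche Reihe, die mit
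der Theorie der Modulformen nahe verbunden ist, Arch. Math. Naturvid.
\textbf{43} (1940), 47--50.

\bibitem{Se2} A. Selberg, On the estimation of Fourier coefficients of modular
forms, Proc. Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 1--15.

\bibitem{Ti} E. C. Titchmarsh, The theory of the Riemann zeta-function, 2nd ed.,
Oxford University Press, 1986.

\end{thebibliography}

\end{document}
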